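\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks[2]

\newtheorem{tha}{Theorem}[section]
\renewcommand{\thetha}{\thesection.\Alph{tha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{sett}[thm]{Setup}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tw}{\operatorname{tw}}

\title{Optimal Linear Ramsey Bounds for Degenerate Hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05D10, 05C55, 05C65}
\keywords{Ramsey theory, degeneracy, dependent random choice.}

\begin{document}
\begin{abstract}
Suppose that the $n$ vertices of a $k$-uniform hypergraph can be ordered so that each has at most $d$ earlier neighbors. For $k\ge3$ we prove that its $b$-color Ramsey number is at most $\tw_k(O_{k,b}(d))\,n$, where $\tw_k$ is the tower of height $k$. No bound on the maximum degree is needed, and the result is best possible for $b\ge4$. For graphs and two colors we prove the bound $2^{O(d^{3/2}\log^2d)}n$, which improves the best known bound $2^{O(d^2)}n$.
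\end{abstract}
\maketitle

\section{Introduction}
A {\bf $k$-graph}, or $k$-uniform hypergraph, consists of vertices and of $k$-element sets of vertices called edges. Its {\bf Ramsey number} $R_b(H)$ is the smallest $N$ for which every coloring of the $k$-subsets of an $N$-set with $b$ colors contains a copy of $H$ in one color. Two distinct vertices are {\bf neighbors} if they lie in a common edge, and the {\bf degree} of a vertex counts its neighbors. We put $\tw_1(x)=x$ and $\tw_{i+1}(x)=2^{\tw_i(x)}$. Logarithms are to base $2$, and always $k,b\ge2$.

Chv\'atal, R\"odl, Szemer\'edi and Trotter \cite{CRST} proved that graphs of bounded degree have linear Ramsey numbers. After the $3$-uniform case had been settled in \cite{CFKO,NORS}, hypergraph regularity gave the general statement.

\begin{tha}[Ishigami \cite{I}; for $b=2$ also Cooley et al.\ \cite{CFKO2}]\label{thA}
Every $k$-graph $H$ with $n$ vertices and maximum degree at most $d$ has $R_b(H)=O_{k,b,d}(n)$.
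\end{tha}

This theorem has since been improved in two directions. The first concerns the constant, whose growth is now known for at least four colors.

\begin{tha}[Conlon--Fox--Sudakov \cite{CFS09} for $k\ge4$; Dragani\'c--Sudakov \cite{DS} for $k=2,3$]\label{thB}
If every vertex of an $n$-vertex $k$-graph $H$ lies in at most $\Delta$ edges, then $R_b(H)\le\tw_k(O_{k,b}(\Delta))\,n$.
\end{tha}

\begin{tha}[Brada\v{c}--Hunter--Sudakov \cite{BHS}]\label{thC}
There is $c_k>0$ such that for all $n\ge\Delta\ge1/c_k$ some $n$-vertex $k$-graph $H$, with every vertex in at most $\Delta$ edges, has $R_4(H)\ge\tw_k(c_k\Delta)\,n$.
\end{tha}

The second direction weakens the hypothesis. Call $H$ {\bf $d$-degenerate} if its vertices can be ordered so that each has at most $d$ earlier neighbors. This is the skeletal degeneracy of \cite{FSSTZ}. It allows vertices of arbitrarily large degree. (If one counts earlier edges instead of earlier neighbors, linearity fails \cite{KR}.)

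\begin{tha}[Lee \cite{Lee} for graphs; Fox--Sankar--Simkin--Tidor--Zhou \cite{FSSTZ}]\label{thD}
Every $d$-degenerate $k$-graph $H$ on $n$ vertices has $R_b(H)=O_{k,b,d}(n)$.
\end{tha}

We obtain the constant of Theorem \ref{thB} under the hypothesis of Theorem \ref{thD}.

\begin{thm}[Main Theorem]\label{main}
For $k\ge3$ and $b\ge2$ there is $C=C(k,b)$ such that, for all $d,n\ge1$, every $d$-degenerate $k$-graph $H$ on $n$ vertices satisfies
\[
R_b(H)\le\tw_k(Cd)\,n .
\]
\end{thm}

A $k$-graph with every vertex in at most $\Delta$ edges is $(k-1)\Delta$-degenerate. So Theorem \ref{main} contains Theorem \ref{thB} for $k\ge3$, and by Theorem \ref{thC} it is optimal up to the value of $C$ for every $b\ge4$.

The theorem follows from a comparison with a single small hypergraph. Let $\chi(H)$ be the least number of classes into which $V(H)$ can be split so that no class contains two neighbors. A $d$-degenerate $H$ has $\chi(H)\le d+1$. Let $K^{(k)}_\ell[w]$ be the $k$-graph with $\ell$ parts of size $w$ whose edges are the $k$-sets meeting $k$ different parts, and let $K^{(k)}_\ell=K^{(k)}_\ell[1]$.

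\begin{thm}\label{red}
There is an absolute constant $C$ such that every $d$-degenerate $k$-graph $H$ with $n$ vertices, at least one edge and $\chi(H)=\chi$ satisfies
\[
R_b(H)\le R_b\bigl(K^{(k)}_{2\chi}[5d]\bigr)^{C}\,n .
\]
For $k=3$ this gives $R_b(H)\le 2^{b^{O(b\chi)}d^2}n$.
\end{thm}

The factor $d^2$ in the last bound is necessary, as a random coloring shows for $H=K^{(3)}_3[\lfloor d/2\rfloor]$. Theorem \ref{red} also places the best constant in Theorem \ref{thD} between $R_b(K^{(k)}_{d+1})/(d+1)$ and $R_b(K^{(k)}_{10d(d+1)})^C$. Hence for two or three colors its tower height is that of the Ramsey numbers of complete $k$-graphs, whose determination is a well-known open problem.

One would like Theorem \ref{main} to hold for $k=2$ as well. For two colors this is Sudakov's conjecture \cite{Sud} that $R_2(H)\le2^{O(d)}n$. The best known bound is $2^{O(\chi d)}n\le 2^{O(d^2)}n$, due to Chen and Lin \cite{CL}; it is also the case $k=2$ of Theorem \ref{red}. We do not prove the conjecture, but we lower the power of $d$.

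\begin{thm}\label{graph}
For $d\ge2$, every $d$-degenerate graph $H$ on $n$ vertices satisfies
\[
R_2(H)\le 2^{O(d^{3/2}\log^2d)}\,n .
\]
\end{thm}

For graphs and three or more colors we do not improve on the exponent $d^2$.

Several of our tools come from earlier work. Embedding randomly and greedily, while controlling moments of the reciprocal sizes of the candidate sets, is Lee's idea \cite{Lee}. Chen and Lin \cite{CL} built all host sets from one random clique, by deleting one block at a time, and chose its order by pigeonholing a ratio of densities. Our frames are a hypergraph version of their construction. Fixed host vertices serve as stand-ins for the unembedded vertices of an edge also in \cite{FSSTZ,DS}. Our analysis of the embedding differs from those of \cite{Lee,CL}. It uses no layers and no random partition of the host, and it lets the order of embedding depend on earlier random choices. This last feature is what we need for Theorem \ref{graph}. The other new ingredient is Lemma \ref{multi}(ii) below, on which the case $k=3$ depends.

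\section{Statements of Multipartite Lemma and Main Lemma}
We begin with the estimates that turn Theorem \ref{red} into Theorem \ref{main}.

\begin{lemma}[Multipartite Lemma]\label{multi}
Let $\ell\ge k$ and $w\ge1$.
\begin{enumerate}
\item[(i)] If $R=R_b(K^{(k)}_\ell)$, then $R_b(K^{(k)}_\ell[w])\le(\ell w)^2(bR^\ell)^{w^\ell}$.
\item[(ii)] For $k=3$ we have $R_b(K^{(3)}_\ell[w])\le2^{b^{O(b\ell)}w^2}$, with an absolute implied constant.
\end{enumerate}
\end{lemma}

Part (i) is the standard argument of Erd\H{o}s \cite{E64}. Conlon, Fox and Sudakov \cite{CFS11} proved (ii) with a coefficient of $w^2$ that is doubly exponential in $\ell$, and they expected that this dependence could be improved. We need the single exponential, which is optimal for $b\ge4$ already when $w=1$.

\begin{sett}\label{setup}
Let $G$ be a $k$-graph on a set $\Omega$ of $N$ vertices, and let $m\ge k$ and $w\ge1$ be integers. Let $H$ be a $k$-graph on $n$ vertices, with a map $\pi:V(H)\to\{1,\dots,m\}$ that gives different values to neighbors.
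\end{sett}

\begin{df}[Frames]
An {\bf $i$-frame} is a sequence $T=(T_1,\dots,T_i)$ of {\bf blocks} $T_1,\dots,T_i\in\Omega^w$ such that any $k$ entries from $k$ different blocks form an edge of $G$. Let $p_iN^{iw}$ be the number of $i$-frames. Deleting a block from a frame leaves a frame. We assume $p_m>0$ and put
\[
\rho:=p_{m-1}/p_m\ge1 .
\]
\end{df}

\begin{df}[Candidates]
Let $T$ be an $m$-frame, $S\subset V(H)$, $y\in\Omega^S$ and $v\in V(H)\setminus S$. A vertex $x\in\Omega$ is a {\bf candidate} for $v$ if every edge $e\ni v$ of $H$ becomes an edge of $G$ whenever we replace $v$ by $x$, each $u\in e\cap S$ by $y_u$, and each remaining $u\in e$ by an arbitrary entry of $T_{\pi(u)}$. We write $L_v(T,y)$ for the set of candidates. It depends neither on the block $T_{\pi(v)}$ nor on those $y_u$ for which $u$ is not a neighbor of $v$.
\end{df}

\begin{df}[The embedding process]
A {\bf schedule} is a rule which, given the images chosen so far, either stops or names a new vertex of $H$. It is {\bf $(d,\Delta)$-bounded} if each $v$ has a fixed set $\Gamma_v$ of at most $\Delta$ neighbors such that, whenever $v$ is named, its previously named neighbors form a subset of $\Gamma_v$ of size at most $d$.

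Choose an $m$-frame $T$ uniformly at random and follow the schedule. When $v$ is named, let $L_v$ be its set of candidates with respect to $T$ and the images chosen so far. If at most half of $L_v$ has been used, choose the image $Y_v$ uniformly from the unused part of $L_v$. Otherwise say that $v$ is {\bf jammed}, and choose $Y_v$ uniformly from all of $L_v$. Let $W$ be the set of vertices named by the end.
\end{df}

\begin{lemma}[Main Lemma -- Embedding along a Frame]\label{ML}
There is an absolute constant $N_0$ with the following property. In Setup \ref{setup}, let $d,\Delta\ge1$ and $w\ge5d$, let the schedule be $(d,\Delta)$-bounded, and put
\[
t:=w-d,\qquad A:=\bigl(\rho\,(4\Delta)^{2d}\bigr)^{1/t}.
\]
Then the process is well defined, and the following hold.
\begin{enumerate}
\item[(i)] $Y$ maps every edge of $H$ contained in $W$ to an edge of $G$.
\item[(ii)] If $S\subset V(H)$, $1\le|S|\le d$ and $\mathcal B\subset\Omega^S$, then
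\[
\Prob[S\subset W,\ Y_S\in\mathcal B]\le\bigl((2A/N)^{|S|}\,|\mathcal B|\bigr)^{1/2}.
\]
\item[(iii)] If $N\ge\max\{N_0,\,A^8,\,d^8,\,\sqrt n,\,100A\sqrt{n\,\Ex|W|}\}$, then $Y$ is injective with probability at least $3/4$.
\end{enumerate}
\end{lemma}

\section{Proof of Main Lemma}
\begin{claim}[The frame supplies candidates]\label{c1}
Whenever $v$ is named, all entries of $T_{\pi(v)}$ lie in $L_v$. Moreover, (i) holds.
\end{claim}
\begin{proof}
At all times, each edge of $H$ becomes an edge of $G$ if we replace its embedded vertices by their images and each other vertex $u$ by any entry of $T_{\pi(u)}$. This is true at the start because $T$ is a frame, and it is preserved by the definition of a candidate. Both assertions follow.
\end{proof}

In particular $L_v\ne\emptyset$, so the process is well defined. Put $\omega_v:=N/|L_v|$ for $v\in W$ and $\omega_v:=0$ otherwise. Whether or not $v$ is jammed, at the step where it is named we have
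\begin{equation}\label{spread}
\Prob[Y_v=x\mid\text{past}]\le2/|L_v|\qquad\text{for all }x\in\Omega .
\end{equation}

\begin{claim}[Comparison with uniform images]\label{c2}
For every $S\subset V(H)$ and every function $f\ge0$,
\[
\Ex\Bigl[f(T,Y_S)\prod_{u\in S}(2\omega_u)^{-1};\ S\subset W\Bigr]\le N^{-|S|}\sum_{y\in\Omega^S}\Ex f(T,y).
\]
\end{claim}
\begin{proof}
Fix $T$ and $y\in\Omega^S$. Consider the product of $\one[Y_u=y_u]\,|L_u|/2$ over those $u\in S$ that have been embedded so far. By \eqref{spread} it is a nonnegative supermartingale, and it starts at $1$. Hence
\[
\Ex\Bigl[\one[Y_S=y]\prod_{u\in S}(2\omega_u)^{-1};\ S\subset W\Bigm|T\Bigr]\le N^{-|S|}.
\]
Multiply by $f(T,y)$, sum over $y$ and average over $T$.
\end{proof}

\begin{claim}[Candidate sets are usually large]\label{c3}
For every $v$ we have $\Ex\,\omega_v^t\le A^t$.
\end{claim}
\begin{proof}
Fix $v$ and $S\subset\Gamma_v$ with $|S|\le d$. For $y\in\Omega^S$ let $f(T,y):=(N/|L_v(T,y)|)^w$ if all entries of $T_{\pi(v)}$ lie in $L_v(T,y)$, and let $f(T,y):=0$ otherwise. We sum $f(T,y)$ over all $m$-frames $T$. The blocks other than $T_{\pi(v)}$ can be chosen in at most $p_{m-1}N^{(m-1)w}$ ways, and they determine $L_v(T,y)$. At most $|L_v(T,y)|^w$ choices of the last block then contribute. So the sum is at most $p_{m-1}N^{mw}$, that is,
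\[
\Ex f(T,y)\le\rho .
\]

Let $\omega^*$ be the maximum of $1$ and the numbers $\omega_u$, $u\in\Gamma_v$. If $v$ is named and $S$ is the set of its previously named neighbors, then $f(T,Y_S)=\omega_v^w$ by Claim \ref{c1}, and $\prod_{u\in S}2\omega_u\le(2\omega^*)^d$. There are at most $(2\Delta)^d$ possible sets $S$, so Claim \ref{c2} gives
\[
\Ex\bigl[\omega_v^w(2\omega^*)^{-d}\bigr]\le(2\Delta)^d\rho .
\]
Let $M:=\max\{1,\max_u\Ex\,\omega_u^t\}$, which is finite. Then $\Ex(\omega^*)^t\le2\Delta M$. Since $t+d=w$, H\"older's inequality yields
\[
\Ex\,\omega_v^t\le\Ex\bigl[\omega_v^w(2\omega^*)^{-d}\bigr]^{t/w}\,\Ex\bigl[(2\omega^*)^t\bigr]^{d/w}
\le\bigl((4\Delta)^d\rho\bigr)^{t/w}(2\Delta M)^{d/w}.
\]
The right side is at least $1$ and does not depend on $v$, so it bounds $M$. Rearranging, we get $M\le\rho(4\Delta)^d(2\Delta)^{d/t}\le A^t$.
\end{proof}

We can now prove (ii). By the Cauchy--Schwarz inequality and Claim \ref{c2}, the square of the probability in (ii) is at most $N^{-|S|}|\mathcal B|\cdot\Ex\prod_{u\in S}2\omega_u$. Since $|S|\le t$, the last expectation is at most $(2A)^{|S|}$ by H\"older's inequality and Claim \ref{c3}.

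For (iii) we use the total load $\Lambda:=\sum_{v\in W}1/|L_v|=\sum_v\omega_v/N$.

\begin{claim}[A small load fills no large set]\label{c4}
Fix $T$ and a set $L\subset\Omega$. Conditionally on $T$, the probability that $\Lambda\le1/10$ and at least half of $L$ is used is at most $e^{-|L|/7}$.
\end{claim}
\begin{proof}
By \eqref{spread} and $1+x\le e^x$, the product of $2^{\one[Y_u\in L]}e^{-2|L|/|L_u|}$ over the vertices $u$ embedded so far is a nonnegative supermartingale. On the event in question its final value is at least $2^{|L|/2}e^{-|L|/5}\ge e^{|L|/7}$. Apply Markov's inequality.
\end{proof}

Assume the hypothesis of (iii). Claim \ref{c3} and two uses of Cauchy--Schwarz give
\[
N\,\Ex\Lambda\le A\sum_v\Prob[v\in W]^{1/2}\le A\sqrt{n\,\Ex|W|}\le N/100 .
\]
So $\Prob[\Lambda>1/10]\le1/10$. As $t\ge4$, the probability that $|L_v|<N^{1/4}$ for some $v\in W$ is at most $n(AN^{-3/4})^4\le N^{-1/2}$.

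Given $T$, each set $L_v$ is determined by $v$, by a set of at most $d$ neighbors and by their images. This leaves at most $n(n+1)^dN^d\le N^{6d}$ possible sets. Apply Claim \ref{c4} to each of them that has size at least $N^{1/4}$. Altogether, the probability that some vertex is jammed is at most
\[
\tfrac1{10}+N^{-1/2}+N^{6d}e^{-N^{1/4}/7}.
\]
This is at most $1/4$, because $d\le N^{1/8}$ and $N\ge N_0$. If no vertex is jammed, then $Y$ is injective. This proves Lemma \ref{ML}.\qed

\section{Proof of the Main Theorem}
We use the following double count twice. If $F$ has $f$ vertices and $N\ge R=R_b(F)$, then in any $b$-coloring on $N$ vertices the number of $f$-sets that span a monochromatic $F$ is at least
\begin{equation}\label{super}
\binom NR\Big/\binom{N-f}{R-f}=\binom Nf\Big/\binom Rf\ge(N/R)^f .
\end{equation}

\begin{proof}[Proof of Lemma \ref{multi}]
(i) Let $N=(\ell w)^2(bR^\ell)^{w^\ell}$. By \eqref{super}, in some color at least a proportion $\varepsilon=1/(bR^\ell)$ of all $\ell$-tuples form cliques. Replace the coordinates, one at a time, by $w$ independent copies. By Jensen's inequality, the proportion of tuples all of whose transversals are cliques is afterwards at least the $w$-th power of what it was before. Thus $p_\ell\ge\varepsilon^{w^\ell}$. The proportion of tuples with a repeated entry is less than $(\ell w)^2/N=\varepsilon^{w^\ell}$. So some $\ell$-frame has distinct entries, as required.

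(ii) The first step follows the block form of the Erd\H{o}s--Rado argument in \cite{CFS11}, except that we never shrink a block. Put
\[
h:=R_b(K^{(2)}_{2\ell})\le b^{2b\ell},\quad M:=bh^2w,\quad Q:=b^{hM},\quad N:=4QM(2Q)^{hM}.
\]
Then $\log N\le b^{O(b\ell)}w^2$. Color the triples of an $N$-set $S_0$ with $b$ colors. For $i=1,\dots,h$ we find disjoint sets $U_i,S_i\subset S_{i-1}$ with $|U_i|=M$ and $|S_i|\ge(2Q)^{-M}|S_{i-1}|$, and with the following property. For each $x\in U_1\cup\dots\cup U_{i-1}$, all triples $\{x,y,z\}$ with $y\in U_i$ and $z\in S_i$ have the same color, which we call $\gamma(x,i)$.

To do so, label each pair $\{y,z\}\subset S_{i-1}$ by the list of colors of $\{x,y,z\}$ over all $x\in U_1\cup\dots\cup U_{i-1}$. There are at most $Q$ labels, and $s:=|S_{i-1}|\ge4QM$. So the pairs with some one label form a graph of average degree $\bar d\ge(s-1)/Q\ge M+s/(2Q)$. By convexity, some $M$-set $U_i$ has at least
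\[
s\binom{\bar d}{M}\Big/\binom sM\ge s(2Q)^{-M}
\]
common neighbors in this graph. They form $S_i$.

Now choose $x_a\in U_a$ uniformly and independently for $a=1,\dots,h$, and give each pair $a<i$ the color $\gamma(x_a,i)$. There is always a monochromatic set of $2\ell$ indices. So there are a fixed $2\ell$-set $I$ and a fixed color $c$ such that $I$ has color $c$ with probability at least $b^{-1}h^{-2\ell}$. By independence, this probability equals $\prod_{a\in I}|U'_a|/M$, where
\[
U'_a:=\{x\in U_a:\gamma(x,i)=c\text{ for all }i\in I\text{ with }i>a\}.
\]
Therefore at most $\ell$ of the $2\ell$ factors are less than $1/(bh^2)$. So at least $\ell$ of the sets $U'_a$ have size at least $w$. Every triple meeting three of these sets has color $c$.
\end{proof}

\begin{claim}[Choice of the color]\label{ratio}
Let $\ell\ge k$ and $N\ge R=R_b(K^{(k)}_{2\ell}[w])$. In every $b$-coloring of the $k$-subsets of an $N$-set, there are a color class $G$ and an integer $m\in(\ell,2\ell]$ with $p_m>0$ and $p_{m-1}/p_m\le R^{3w}$.
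\end{claim}
\begin{proof}
By \eqref{super}, some color has $p_{2\ell}\ge b^{-1}R^{-2\ell w}$. The product of the $\ell$ ratios $p_{m-1}/p_m$ with $\ell<m\le2\ell$ is at most $1/p_{2\ell}$. So one of them is at most $b^{1/\ell}R^{2w}$. Finally $b<\binom Rk\le R^\ell$, since otherwise all $k$-subsets of an $R$-set could be given distinct colors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{red}]
Since $H$ has an edge, $\chi\ge k$. Put $w=5d$ and $R=R_b(K^{(k)}_{2\chi}[w])$, so that $R\ge20d$, and let $N=R^Cn$. Take $G$ and $m$ from Claim \ref{ratio} with $\ell=\chi$. Name all vertices of $H$ in an order in which each has at most $d$ earlier neighbors. This schedule is $(d,d)$-bounded, $|W|=n$, and
\[
A\le R^{15/4}(4d)^{1/2}\le R^5 .
\]
If $C$ is a large absolute constant, the hypothesis of Lemma \ref{ML}(iii) holds. Hence $G$ contains $H$. The bound for $k=3$ follows from Lemma \ref{multi}(ii).
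\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that $H$ has an edge, and then $d\ge2$. Recall that $\chi\le d+1$. For $k=3$, Theorem \ref{red} gives $R_b(H)\le2^{2^{O_b(d)}}n$. For $k\ge4$ we use the bound $R_b(K^{(k)}_\ell)\le\tw_k(O_{k,b}(\ell))$ of Erd\H{o}s and Rado \cite{ER}. With Lemma \ref{multi}(i) it gives
\[
\log R_b\bigl(K^{(k)}_{2\chi}[5d]\bigr)\le2^{O(d\log d)}\tw_{k-1}(O_{k,b}(d))\le\tw_{k-1}(O_{k,b}(d)),
\]
where the last step uses $k-1\ge3$. Now apply Theorem \ref{red}.
\end{proof}

\section{Proof of the Theorem for Graphs}
A frame for a $d$-degenerate graph has about $d^2$ entries, so Lemma \ref{ML} loses a factor $2^{O(d^2)}$. We can afford this loss for a sufficiently small part of $H$. The rest of $H$ is embedded greedily, in stages, into a chain of nested sets. The greedy step is that of Graham, R\"odl and Ruci\'nski \cite{GRR}, and consecutive sets are linked by dependent random choice as in \cite{Con,FS09}.

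Fix an order of $H$ in which each vertex has at most $d$ earlier neighbors. Choose absolute constants $1\ll C_1\ll C_2$. By Theorem \ref{red} we may assume that $d$ is large in terms of them. Put
\[
\delta=d^{-5},\quad J=2C_1d^2,\quad j=\lceil C_2d^{3/2}\log d\rceil,\quad\beta=2^{-j},\quad\eta=2^{-4J},\quad D=4d,
\]
\[
h=\lceil\log(1/\delta)\rceil,\qquad j_0=2h(10j+2)+1,\qquad N=2^{3j_0}n .
\]
Then $j_0=O(d^{3/2}\log^2d)$. We color $K_N$ red and blue and look for a monochromatic $H$.

\subsection*{The chain of host sets}
The {\bf density} of a color in a set $X$ is the number of ordered pairs of that color in $X$, divided by $|X|^2$. We call $X$ {\bf pure} if some color has density at most $3\delta$. We call $X$ {\bf $\sigma$-mixed} if, for each color and each $L\subset X$ with $|L|\ge\sigma|X|$, fewer than $\sigma|X|$ vertices of $X$ have fewer than $\delta|L|$ neighbors of that color in $L$. In a $\sigma$-mixed set $X$, any subset of size at least $\theta|X|$ is $(\sigma/\theta)$-mixed.

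The next claim is a form of the dichotomy used in \cite{GRR,FS08}.

\begin{claim}[Mixed or pure]\label{g1}
Every set $X$ with $|X|\ge2^{j_0}$ has a subset of size at least $2^{-j_0}|X|$ that is $\beta^{10}$-mixed or pure.
\end{claim}
\begin{proof}
Let $\sigma=\beta^{10}$ and $M=\lceil2^{-j_0}|X|\rceil$, so that $|X|\ge(4/\sigma)^{2h}M$. Suppose that no subset of size at least $M$ is $\sigma$-mixed. We prove the following by induction on $i+i'$. Every $X'\subset X$ with $|X'|\ge(4/\sigma)^{i+i'}M$ contains either a set of size $2^iM$ with red density at most $2^{-i}+2\delta$, or a set of size $2^{i'}M$ with blue density at most $2^{-i'}+2\delta$. The case $i=i'=h$ then gives a pure set.

The statement is trivial if $i=0$ or $i'=0$. Otherwise $X'$ fails to be $\sigma$-mixed, say in red. So there are $B,L\subset X'$, both of size at least $\sigma|X'|$, such that each vertex of $B$ has fewer than $\delta|L|$ red neighbors in $L$. Apply the case $(i-1,i')$ to $B$. Unless we are done, we get $B'\subset B$ of size $2^{i-1}M\le|L|/4$ with red density at most $2^{1-i}+2\delta$. At least $|L|/4$ vertices of $L\setminus B'$ have at most $2\delta|B'|$ red neighbors in $B'$. Apply the case $(i-1,i')$ to these vertices. Unless we are done, we get a second set $L'$ with the same size and the same bound on its red density as $B'$. The red density of $B'\cup L'$ is at most $\frac12(2^{1-i}+2\delta)+\frac12\cdot2\delta=2^{-i}+2\delta$.
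\end{proof}

Put $a=\lceil64dJ/j\rceil$ and $\kappa=2+2a\log(1/\delta)$. Then $\kappa\log d=O(C_1C_2^{-2}j)$, so the choice of $C_2$ ensures that
\begin{equation}\label{kappa}
\kappa\Bigl(1+\frac{j_0}{5j}\Bigr)\le\frac j{100}.
\end{equation}

\begin{claim}[Dependent random choice in both colors]\label{g2}
Every nonempty $\beta^5$-mixed set $X$ has a subset $X'$ with $|X'|\ge2^{-\kappa}|X|$ such that, for each color, at most $\eta^{2D}|X|^D$ tuples in $(X')^D$ have fewer than $\beta|X|$ common neighbors of that color in $X$.
\end{claim}
\begin{proof}
Pick two independent uniform tuples in $X^a$. Let $X'$ consist of the vertices of $X$ joined in red to all of the first tuple and in blue to all of the second. At least half of the vertices of $X$ have at least $\delta|X|$ neighbors of each color in $X$. Hence $\Ex|X'|\ge\frac12\delta^{2a}|X|=2^{1-\kappa}|X|$, and so $|X'|\ge2^{-\kappa}|X|$ with probability at least $2^{-\kappa}$.

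A tuple with fewer than $\beta|X|$ common neighbors of some color in $X$ lies in $(X')^D$ with probability at most $\beta^a$. So the number of such tuples in $(X')^D$ exceeds $2^{\kappa+1}\beta^a|X|^D$ with probability at most $2^{-\kappa-1}$. Finally, $2^{\kappa+1}\beta^a=8(\beta/\delta^2)^a\le\beta^{a/2}\le\eta^{2D}$.
\end{proof}

We now build sets $X_1\supset X_2\supset\dots\supset X_{r+1}$, each $\beta^5$-mixed or pure. Obtain $X_1$ by applying Claim \ref{g1} to the whole vertex set. Having defined $X_s$, stop and put $r=s-1$ if
\begin{equation}\label{stop}
2^{j(s-1)}>n,\quad\text{or}\quad X_s\text{ is pure},\quad\text{or}\quad j(s-1)\ge C_1d^2 .
\end{equation}
Otherwise apply Claim \ref{g2} to $X_s$ to get $X'$. If $X'$ is $\beta^5$-mixed, let $X_{s+1}=X'$. If not, obtain $X_{s+1}$ by applying Claim \ref{g1} to $X'$.

A $\beta^{10}$-mixed set stays $\beta^5$-mixed until it has shrunk by a factor $\beta^5$. So more than $5j/\kappa$ uses of Claim \ref{g2} separate any two uses of Claim \ref{g1}. By \eqref{kappa},
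\begin{equation}\label{size}
|X_s|\ge2^{-j_0-j(s-1)/100}N=2^{2j_0-j(s-1)/100}\,n .
\end{equation}
As we continue only when $2^{j(s-1)}\le n$, this also shows inductively that $|X'|\ge2^{j_0}$, as Claim \ref{g1} requires. The sets $X_1,\dots,X_r$ are $\beta^5$-mixed. Since $d$ is large,
\begin{equation}\label{J}
\Delta:=2^{j(r+1)}\le2^J\qquad\text{and}\qquad|X_{r+1}|\ge2^{-J}N\ge\eta N .
\end{equation}

\begin{df}[Safe tuples]
Given a color $c$ and $s\le r$, let $\mathcal B_s$ be the set of tuples in $X_{s+1}^D$ with fewer than $\beta|X_s|$ common neighbors of color $c$ in $X_s$. For $0\le i\le D$, a tuple in $X_{s+1}^i$ is {\bf $s$-safe} if it has fewer than $(\eta N)^{D-i}$ extensions to a member of $\mathcal B_s$. This does not depend on the order of its entries.
\end{df}

By Claim \ref{g2} we have $|\mathcal B_s|\le\eta^{2D}N^D$ for either color. Counting extensions, and using \eqref{J}, we obtain three facts.
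\begin{enumerate}
\item[(S1)] The empty tuple is $s$-safe, and at most $\eta^D(\eta N)^i\le\eta^D|X_{r+1}|^i$ tuples of length $i$ are not $s$-safe.
\item[(S2)] An $s$-safe tuple of length less than $D$ has fewer than $\eta N$ extensions by one vertex that are not $s$-safe.
\item[(S3)] An $s$-safe tuple has at least $\beta|X_s|$ common neighbors of color $c$ in $X_s$. Indeed, otherwise all its $|X_{s+1}|^{D-i}$ extensions would lie in $\mathcal B_s$.
\end{enumerate}

\subsection*{The first part of the embedding}
Call $Z\subset V(H)$ {\bf closed} if every vertex outside $Z$ has fewer than $2d$ neighbors in $Z$. The smallest closed set $\overline Z\supset Z$ is obtained by repeatedly adding a vertex with at least $2d$ neighbors in the current set. It spans at least $2d(|\overline Z|-|Z|)$ and at most $d|\overline Z|$ edges, so $|\overline Z|\le2|Z|$.

Let $V_1=V(H)$. Let $V_{s+1}\subset V_s$ be the closure of the set of those vertices of $V_s$ that have more than $4d\,2^j$ neighbors in $V_s$. Then $|V_{s+1}|\le2^{-j}|V_s|$. A vertex of $V_s\setminus V_{s+1}$ is said to have {\bf rank} $s$. Let $Z$ consist of $V_{r+1}$ and all vertices of degree more than $\Delta$ in $H$. Then $|Z|\le2^{1-jr}n$.

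\begin{claim}[Embedding the high degrees]\label{g3}
There are a color $c$, a closed set $W\supset Z$ with $|W|\le12\cdot2^{-jr}n$, and an embedding of $H[W]$ into $X_{r+1}$ in color $c$, with the following property. For every $v\notin W$, of rank $s$ say, the images of the neighbors of $v$ in $W$ form an $s$-safe tuple.
\end{claim}
\begin{proof}
If $2^{jr}>n$, then $Z=\emptyset$, and we take $W=\emptyset$ and either color. So assume $2^{jr}\le n$, and write $X=X_{r+1}$. By \eqref{size},
\begin{equation}\label{X}
|X|\ge2^{2j_0}n^{0.99}\ge\Delta^{0.99}.
\end{equation}
We shall apply Lemma \ref{ML} with $\Omega=X$, with $3d$ in place of $d$, and with $w=300d$, so that $t=297d$.

If $X$ is pure, let $c$ be its majority color and let $m=d+1$. Then $p_m\ge1-(mw)^2(3\delta+1/|X|)\ge1/2$, so $\rho\le2$. If $X$ is not pure, then $jr\ge C_1d^2$ by \eqref{stop}. In this case take $c$ and $m$ from Claim \ref{ratio} with $\ell=d+1$. There $R\le4^{2\ell w}=2^{O(d^2)}$, so the choice of $C_1$ gives $R\le|X|$ and $\rho^{1/t}\le R^4\le\Delta^{1/100}$. In both cases $m\ge\chi(H)$ and
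\[
A=\rho^{1/t}(4\Delta)^{6/297}\le\Delta^{1/20}.
\]

The schedule works in rounds, and within a round it follows our fixed order of $H$. The first round names $\overline Z$. After each round, call an unnamed vertex of rank $s$ {\bf troubled} if the images of its named neighbors do not form an $s$-safe tuple. If there is no troubled vertex, stop. Otherwise the next round names all new vertices in the closure of the set of named and troubled vertices.

This schedule is $(3d,\Delta)$-bounded. For $v\in Z$, take as $\Gamma_v$ its earlier neighbors. For $v\notin Z$, take all its neighbors. When such a $v$ is named, fewer than $2d$ of its neighbors come from earlier rounds, and at most $d$ from the current round.

If $v\notin Z$ is ever troubled, then some nonempty set of fewer than $2d$ of its neighbors has an unsafe tuple of images. By (S1) and Lemma \ref{ML}(ii), this has probability at most
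\[
(2\Delta)^{2d}\bigl((2A)^{2d}\eta^{4d}\bigr)^{1/2}=(8A\Delta^2\eta^2)^d\le1/\Delta,
\]
since $\eta\le\Delta^{-4}$. The final set $W$ is the closure of the union of $Z$ and the vertices that were ever troubled. Therefore
\[
\Ex|W|\le2(|Z|+n/\Delta)\le6\cdot2^{-jr}n .
\]
By \eqref{size} it follows that $100A\sqrt{n\,\Ex|W|}\le300\,\Delta^{1/20}2^{-jr/2}n\le|X|$. The other conditions of Lemma \ref{ML}(iii) follow from \eqref{X}. So the map is injective with probability at least $3/4$, and $|W|\le12\cdot2^{-jr}n$ with probability at least $1/2$. Take an outcome in which both hold.
\end{proof}

\subsection*{The remaining vertices}
We extend the embedding of Claim \ref{g3} in stages $s=r,r-1,\dots,1$. Stage $s$ embeds the vertices of rank $s$ outside $W$ into $X_s$, in our fixed order of $H$. For an unembedded $v$ of rank $s$, let $L_v$ be the set of vertices of $X_s$ joined in color $c$ to the images of all embedded neighbors of $v$. During stage $s$ we maintain two properties.
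\begin{enumerate}
\item[(a)] For each unembedded vertex of rank $s'<s$, the images of its embedded neighbors form an $s'$-safe tuple.
\item[(b)] If $v$ is unembedded, has rank $s$, and has $i$ neighbors embedded during this stage, then $|L_v|\ge\beta\delta^i|X_s|$.
\end{enumerate}
The neighbors in (a) lie in $W\cup V_{s'+1}$, so there are always fewer than $D$ of them, and their images lie in $X_{s'+1}$. In (b) we have $i\le d$, and hence $|L_v|\ge\beta^2|X_s|$. At the start of a stage, both properties follow from (S3) together with Claim \ref{g3} or with property (a) of the preceding stage.

Let $u$ be the next vertex to be embedded. We exclude three kinds of vertices from $L_u$.
\begin{itemize}
\item Those already used. There are at most $|W|+|V_s|\le13\cdot2^{-j(s-1)}n\le\beta^3|X_s|$ of them, by \eqref{size}.
\item Those that would violate (a). Since $u\notin Z$, it has at most $\Delta$ neighbors. By (S2) and \eqref{J}, at most $\Delta\eta N\le2^{-2J}|X_s|\le\beta^3|X_s|$ vertices are excluded.
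\item Those that would violate (b). The vertex $u$ has at most $4d\,2^j$ neighbors of rank $s$, and $X_s$ is $\beta^5$-mixed. So at most $4d\,2^j\beta^5|X_s|\le\beta^3|X_s|$ vertices are excluded.
\end{itemize}
As $|L_u|\ge\beta^2|X_s|>3\beta^3|X_s|$, a vertex remains, and we map $u$ to it. After stage $1$ we have a copy of $H$ in color $c$. Hence $R_2(H)\le2^{3j_0}n$, which proves Theorem \ref{graph}.\qed

\end{document}
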